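\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\mst}{\mathrm{mst}}
\newcommand{\rep}{\mathrm{rep}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ball}{\mathrm{ball}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Hc}{\mathcal{H}}

\title{A Polynomial-Time Approximation Scheme for Degree-Restricted Spanning Trees in Euclidean and Doubling Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P$ be a set of $n$ points in a metric space of doubling dimension~$d$, where each $p\in P$ has an integer degree bound $b(p)\ge 3$. The degree-restricted minimum spanning tree problem asks for a shortest spanning tree of $P$ in which each point $p$ has at most $b(p)$ neighbors. It is NP-hard in the Euclidean plane when all bounds are~3, or all are~4. Arora and Chang (2004) gave a quasi-polynomial approximation scheme for these two cases, leaving open whether polynomial time is possible. We show that it is. For any $0<\eps\le 1$ we prove the following.
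\begin{itemize}
\item \textbf{A decomposition by scale.} In any metric space, the problem splits into $O(\log n)$ independent subproblems, at the loss of a factor $1+\eps$. Each subproblem is posed on a weighted mini-ball covering of $P$, whose weights record how many additional edges a mini-ball can accept.
\item \textbf{An approximation scheme.} A deterministic algorithm computes a $(1+\eps)$-approximation that violates no degree bound, in time $f(\eps,d)\cdot n^{O(1)}$. In particular, the problem has an efficient PTAS in Euclidean space of any fixed dimension.
\end{itemize}
\end{abstract}

\section{Introduction}

A minimum spanning tree is the cheapest way to join a set of sites by direct connections. In many networks, however, a site can serve only a few connections. Imposing such limits gives a classical problem that lies between the minimum spanning tree and the traveling salesman problem. It is defined as follows.

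Let $P$ be a set of $n\ge 2$ points in a metric space. We write $|pq|$ for the distance between $p$ and $q$, and $\ell(F)$ for the total length of an edge set~$F$. Each point $p$ has an integer \emph{degree bound} $b(p)\ge 3$. A spanning tree $T$ of $P$ is \emph{feasible} if $\deg_T(p)\le b(p)$ for all $p$. The \emph{degree-restricted MST problem} is to find a feasible tree of minimum length. We denote this length by $\opt$, and the length of an unrestricted minimum spanning tree by $\mst$. The space has \emph{doubling dimension} at most $d\ge1$ if $2^d$ balls of half the radius suffice to cover any ball. Euclidean space of dimension $d$ has doubling dimension~$O(d)$.

Table~\ref{tab} compares our result with earlier work. Two remarks help in reading it.

\begin{table}[t]
\centering
\begin{tabular}{c|cccc}
space & degree bound & approx. & time & ref.\\ \hline
plane & 3 & $1.402$ & polynomial & \cite{Chan}\\
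 & 4 & $1.1381$ & polynomial & \cite{JR}\\
 & 3 or 4 & $1+\eps$ & quasi-polynomial & \cite{AC}\\ \hline
any metric & $b\ge3$ & $1+1/(b-1)$ & polynomial & \cite{SL} with \cite{FKKRY}\\ \hline
doubling, incl.\ $\mathbb{R}^d$ & any $b(p)\ge3$ & $1+\eps$ & $f(\eps,d)\cdot n^{O(1)}$ & here
\end{tabular}
\caption{Algorithms for the degree-restricted MST problem that respect all degree bounds.}
\label{tab}
\end{table}

\paragraph{About the running time.}
We count arithmetic operations on distances. The exponent of $n$ is an absolute constant. The factor $f(\eps,d)$ is doubly exponential, so the algorithm is not meant for practical use.

\paragraph{About the degree bounds.}
Our bounds may differ from point to point, but they must be at least~3. The uniform bound~2 gives the path version of the traveling salesman problem, to which the Euclidean schemes of Arora~\cite{Arora} and Mitchell~\cite{Mitchell} apply. We do not treat instances that mix the bound~2 with larger bounds.

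\paragraph{Our result and relation to previous work.}
Every planar point set has a minimum spanning tree of maximum degree at most~5~\cite{MS}. For the bounds 3 and~4 the planar problem is NP-hard, by Papadimitriou and Vazirani~\cite{PV} and by Francke and Hoffmann~\cite{FH}, respectively. Khuller, Raghavachari and Young~\cite{KRY} obtained the ratios $1.5$ and $1.25$ for these cases. Their ratios were improved by Chan~\cite{Chan} and by Jothi and Raghavachari~\cite{JR}. Singh and Lau~\cite{SL} showed that, in any graph, length at most $\opt$ is achievable if each bound may be exceeded by one. In a metric space, the method of Fekete et al.~\cite{FKKRY} removes this excess at the cost shown in the table.

The closest earlier result is the quasi-polynomial scheme of Arora and Chang~\cite{AC}, which adapts Arora's quadtree method; see~\cite{survey} for background. We know of no earlier polynomial-time scheme, even in the plane. Theorem~\ref{thm:main} gives one for all spaces of bounded doubling dimension.

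\paragraph{Our technique and relation to previous work.}
One of our tools is the \emph{mini-ball covering} of De~Berg, Biabani and Monemizadeh~\cite{BBM}. To solve $k$-center with outliers, they replace each small ball by one representative whose weight is the number of points in the ball. Positions are thus rounded, while the counts that the constraint depends on stay exact. The doubling property bounds the number of representatives.

Our weights play a similar role for degree constraints. A tree has average degree below~2, so we give $p$ the weight $b(p)-2$. Seen from far away, the weight of a mini-ball is then the number of additional edges that it can accept. One covering is not enough, because a tree has edges on many scales. We therefore split the scales into bands and use one covering per band. The main difficulty is that all bands compete for the same degrees. We prove that they can nevertheless be solved independently (Section~\ref{sec:bands}). We then show that each band has very small treewidth once a few representatives are set aside (Section~\ref{sec:ptas}).

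Several other ingredients are borrowed. Degree violations are repaired by the method of Fekete et al.~\cite{FKKRY}. The bands are positioned by a shifting argument~\cite{Baker,HM}. Relating the length of a tree to the components of threshold graphs is familiar from~\cite{CRT}. Hierarchical ball carving, and charging cuts to dense regions, follow the schemes of Talwar~\cite{Talwar} and of Bartal, Gottlieb and Krauthgamer~\cite{BGK} for the traveling salesman problem.

\section{Degree bounds can be replaced by prices}

A \emph{price function} on a set $S\subseteq P$ is a map $f:S\to\mathbb{R}_{\ge0}$ with $|f(p)-f(q)|\le|pq|$ for all $p,q\in S$. The two lemmas of this section are known. Their short proofs are included in the appendix.

\begin{lemma}[Duality]\label{lem:dual}
Let each $p\in S$ have an integer demand $a(p)\ge0$ and an integer capacity $c(p)\ge 0$, and let $0<H\le\infty$. A unit of demand at $p$ can be sent to a point $q$ at cost $|pq|$, or dropped at cost~$H$. Each $q$ may receive at most $c(q)$ units. If $H=\infty$, assume $\sum_p a(p)\le\sum_p c(p)$. Then the minimum cost of handling all demand is the maximum of $\sum_p f(p)(a(p)-c(p))$ over all price functions $f\le H$.
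\end{lemma}

The \emph{penalty} of a spanning tree $T$, feasible or not, is
\[
\pi(T):=\max_f\ \sum_{p\in P}f(p)\bigl(\deg_T(p)-b(p)\bigr),
\]
where $f$ ranges over all price functions on~$P$.

\begin{lemma}[Repair, Fekete et al.~\cite{FKKRY}]\label{lem:repair}
Any spanning tree $T$ can be turned, in polynomial time, into a feasible tree of length at most $\ell(T)+\pi(T)$.
\end{lemma}

It therefore suffices to find a tree for which $\ell(T)+\pi(T)$ is close to $\opt$.

\section{Mini-ball coverings provide independent subproblems}\label{sec:bands}

The results of this section hold in any metric space. Give each point the \emph{weight} $w(p):=b(p)-2\ge1$. We use the following form of the coverings of~\cite{BBM}.

\begin{definition}[Mini-ball covering]
An \emph{$r$-mini-ball covering} of $P$ is a set $V\subseteq P$ of \emph{representatives} at pairwise distances greater than $r$, together with a map $\rep:P\to V$ such that $|p\,\rep(p)|\le r$ for all~$p$. The \emph{mini-ball} of $v\in V$ is $\rep^{-1}(v)$. The \emph{weight} of $v$ is the total weight of its mini-ball.
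\end{definition}

To compute one, repeatedly pick an unassigned point and assign to it all unassigned points within distance~$r$.

\paragraph{Scales and classes.}
Let $K:=\lceil100/\eps\rceil$ and $M:=2^{K^2}$. For an \emph{offset} $o\in\{0,\dots,K^2-1\}$, define
\[
r_0:=\frac{2^o\cdot\mst}{K^2nM},\qquad r_i:=M^ir_0,\qquad H_i:=4Kr_{i+1}.
\]
Let $L$ be the smallest index with $r_L\ge\mst$. Then $L=O(\log n)$. Let $\C_i$ be the set of components of the graph on $P$ that joins all pairs at distance at most~$r_i$. We call these components \emph{classes}. Note that $\C_L=\{P\}$.

For the analysis, fix an optimal feasible tree $T^*$. Let $m_i$ be the number of its edges that are longer than~$r_i$. Then $|\C_i|\le m_i+1$.

\begin{lemma}\label{lem:offset}
For some offset, $\sum_{i=0}^L r_im_i\le 2\,\opt/K^2$.
\end{lemma}
\begin{proof}
The values $r_i$, over all offsets, are distinct terms of one geometric sequence of ratio~2. Those below the length of an edge $e$ sum to at most twice that length. Hence the total of the $K^2$ sums is at most $2\,\opt$.
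\end{proof}

\paragraph{The subproblem of a band.}
For $0\le i<L$, let $V_i$ be an $r_i$-mini-ball covering of $P$, with weights~$w_i$. Each mini-ball lies inside one class of~$\C_i$. An ordered pair $(x,y)$ of distinct representatives is
\begin{itemize}
\item a \emph{link} if the two mini-balls contain points at distance at most $r_i$ from each other;
\item an \emph{arc} if $|xy|\le2r_{i+1}$ and $x,y$ belong to the same class of $\C_{i+1}$.
\end{itemize}
The ends of a link belong to the same class of $\C_i$ and are at distance at most $3r_i$. Links stand for connections that lower bands have paid for.

\begin{definition}[Plan]
A \emph{plan} on $U\subseteq V_i$ is a forest of rooted trees with vertex set $U$, in which each parent--child pair $(x,y)$ is used either as a link or as an arc. If the plan has $z$ roots and $A$ is the set of pairs used as arcs, then its \emph{cost} is
\[
\ell(A)+\pi_U(A)+3H_i(z-1),
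\]
where
\[
\pi_U(A):=\max_{f}\Bigl[\sum_{(x,y)\in A}\bigl(f(x)-f(y)\bigr)-\sum_{v\in U}w_i(v)f(v)\Bigr]
\]
and $f$ ranges over the price functions on $U$ with $f\le H_i$.
\end{definition}

We have $\pi_U(A)\ge0$, by taking $f=0$. Since $f(y)-f(x)\le|xy|$, we also have the following, for any multiset $A$ of pairs:
\begin{equation}\label{eq:drop}
\text{removing a pair from $A$ does not increase $\ell(A)+\pi_U(A)$.}
\end{equation}

We first show that cheap plans exist. Let $E_i$ be the set of edges of $T^*$ whose length is in $(r_i,r_{i+1}]$.

\begin{lemma}[Splitting]\label{lem:split}
There is a plan on $V_i$ of cost at most $\ell(E_i)+5r_im_i+4H_im_{i+1}$.
\end{lemma}
\begin{proof}
Root $T^*$ at a leaf and direct its edges away from the root. Call an edge \emph{short} if its length is at most $r_i$, and \emph{long} if its length exceeds $r_{i+1}$. Let $A$ be the multiset of pairs $(\rep(x),\rep(y))$ for $(x,y)\in E_i$. Each such pair is a loop or an arc, and $\ell(A)\le\ell(E_i)+2r_im_i$. Short edges are mapped to loops or links.

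Every point can be reached from the root, or from the head of a long edge, along short edges and edges of~$E_i$. Hence every representative can be reached from one of at most $m_{i+1}+1$ representatives along links and arcs of~$A$. A search from these representatives gives a plan with at most $m_{i+1}+1$ roots whose arcs lie in~$A$. By~\eqref{eq:drop}, it remains to show that
\begin{equation}\label{eq:split}
\pi_{V_i}(A)\le3r_im_i+H_im_{i+1}.
\end{equation}

Let $D(p)$ be the number of edges of $E_i$ that leave $p$. Let $S(p)$ be the set of children of $p$ that are attached to it by short edges. Define, from the leaves upwards, the \emph{overflow}
\[
u(p):=\max\Bigl\{0,\ D(p)+\sum_{v\in S(p)}u(v)-w(p)\Bigr\}.
\]
Each point has at most $b(p)-1=w(p)+1$ children, so $u(p)\in\{0,1\}$ by induction. The root has one child, so its overflow is~0. If $u(p)=1$, then $D(p)+\sum_{v\in S(p)}u(v)=w(p)+1\ge2$. Summing this over the $n_1$ points with overflow~1 gives $|E_i|+n_1\ge2n_1$. Thus $n_1\le m_i$.

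Let $f\le H_i$ be a price function on $V_i$, and put $\hat f(p):=f(\rep(p))$. Multiply the inequality $D(p)-w(p)\le u(p)-\sum_{v\in S(p)}u(v)$ by $\hat f(p)$, and sum over all~$p$. The left side becomes
\[
\sum_{(x,y)\in E_i}\hat f(x)-\sum_{v\in V_i}w_i(v)f(v).
\]
The right side has one term for each point $v$ with $u(v)=1$. Let $p$ be the parent of~$v$.
\begin{itemize}
\item If $pv$ is short, the term is $\hat f(v)-\hat f(p)\le3r_i$.
\item If $pv$ is long, the term is $\hat f(v)\le H_i$.
\item If $pv\in E_i$, the term is $\hat f(v)$. These terms sum to at most $\sum_{(x,y)\in E_i}\hat f(y)$.
\end{itemize}
Subtracting $\sum_{(x,y)\in E_i}\hat f(y)$ from both sides proves~\eqref{eq:split}.
\end{proof}

Next we show that plans chosen without any coordination can be combined. Each plan may use all of the weight, so their union can violate the degree bounds badly. The point is that the violations are cheap to repair. To see this, we slice an arbitrary price function by height and let each band answer for one slice.

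\begin{lemma}[Merging]\label{lem:merge}
Suppose we are given a plan on $V_i$ of cost $c_i$ for each $0\le i<L$. Then we can compute in polynomial time a spanning tree $T$ of $P$ with
\[
\ell(T)+\pi(T)\le\Bigl(1+\frac4K\Bigr)\Sigma,\qquad\text{where}\quad\Sigma:=\sum_{i<L}\bigl(c_i+4r_im_i\bigr)+9Knr_0 .
\]
\end{lemma}
\begin{proof}
\emph{The tree.} Order the vertices of the plan on $V_i$ so that parents precede their children. The first representative of a class of $\C_i$ is either a root, or the head of an arc that comes from a class with an earlier first representative. Let $A_i$ be the set of these arcs. They form a rooted forest on the classes, with at most one arc entering each class. Let $z_i\ge1$ be the number of classes that no arc of $A_i$ enters. Then $|A_i|\le m_i$, and by~\eqref{eq:drop},
\begin{equation}\label{eq:ci}
\ell(A_i)+\pi_{V_i}(A_i)+3H_i(z_i-1)\le c_i .
\end{equation}

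We build forests $T_0\subseteq\dots\subseteq T_L$ on $P$. The components of $T_i$ will be the classes of $\C_i$, and its edges will have length at most $2r_i$. Let $T_0$ be a spanning forest of the graph that defines~$\C_0$. To obtain $T_{i+1}$, add $A_i$ to $T_i$. The result is a forest with $z_i$ components, each inside a class of $\C_{i+1}$. Then complete these classes with at most $z_i-1$ edges of length at most $r_{i+1}$. The tree $T:=T_L$ satisfies
\begin{equation}\label{eq:len}
\ell(T)\le nr_0+\sum_{i<L}\bigl(\ell(A_i)+H_i(z_i-1)\bigr)\le\Sigma .
\end{equation}

\emph{The slices.} Fix a price function $f$ on $P$. For a function $g$ on $P$, write $\Phi(g):=\sum_pg(p)(\deg_T(p)-b(p))$. Choose $\theta$ uniformly at random from $[K,2K]$. Let $\rho_i:=2r_i$ and $\tau_i:=\theta\rho_i$ for $0\le i\le L$, and let $\tau_{L+1}:=\infty$. Then
\[
f=\min(f,\tau_0)+\sum_{i=0}^Lg_i,\qquad\text{where}\quad g_i:=\min(f,\tau_{i+1})-\min(f,\tau_i).
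\]
Each $g_i$ is a price function, and $g_i\le H_i$ for $i<L$. The first term satisfies $\Phi(\min(f,\tau_0))\le2n\tau_0\le8Knr_0$.

\emph{One slice.} Fix $i<L$, and write $g:=g_i$ and $\rho:=\rho_i$. Root each tree of $T_i$ at the head of the arc of $A_i$ that enters it, or anywhere if there is no such arc. Direct the edges of $T_i$ away from these roots. Then
\[
\sum_pg(p)\bigl(\deg_{T_i}(p)-2\bigr)=\sum_{(u,v)\in T_i}\bigl(g(u)-g(v)\bigr)-2\sum_{\text{roots }y}g(y).
\]
An arc $(x,y)\in A_i$ contributes $g(x)+g(y)$ to $\Phi(g)$, and the heads of these arcs are distinct roots. Exactly $z_i-1$ edges of $T$ lie outside $T_i\cup A_i$, and each contributes at most $2H_i$. Hence
\begin{equation}\label{eq:slice}
\Phi(g)\le\sum_{(u,v)\in T_i}\bigl(g(u)-g(v)\bigr)+\sum_{(x,y)\in A_i}\bigl(g(x)-g(y)\bigr)-\sum_pw(p)g(p)+2H_i(z_i-1).
\end{equation}

We reserve the bottom of the slice to pay for the edges of $T_i$. Let $\varphi:=\max(0,g-2\rho)$, which is a price function bounded by~$H_i$. Every point $p$ satisfies
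\[
g(p)\ge\varphi(\rep(p))+\min(g(p),\rho).
\]
This is trivial if $\varphi(\rep(p))=0$, and otherwise it follows from $|p\,\rep(p)|\le\rho$. Since $w(p)\ge1$, we obtain
\[
\sum_pw(p)g(p)\ge\sum_{v\in V_i}w_i(v)\varphi(v)+\sum_p\min(g(p),\rho).
\]
Moreover, $g(x)-g(y)\le\varphi(x)-\varphi(y)+2\rho$ for each arc, and each point is the head of at most one edge of~$T_i$. So~\eqref{eq:slice} gives
\begin{equation}\label{eq:slice2}
\Phi(g_i)\le\pi_{V_i}(A_i)+4r_im_i+2H_i(z_i-1)+R_i,
\end{equation}
where
\[
R_i:=\sum_{(u,v)\in T_i}\bigl[g_i(u)-g_i(v)-\min(g_i(v),\rho_i)\bigr].
\]
For the top slice, root $T_L=T$ anywhere. The same identity and $w(p)\ge1$ give $\Phi(g_L)\le R_L$.

\emph{The remainders.} The term of an edge $(u,v)$ in $R_i$ is at most $|uv|$, and $|uv|\le\rho_i$. The term can be positive only if $g_i(u)>0$ and $g_i(v)<\rho_i$. In that case $f(u)>\tau_i$ and $f(v)<\tau_i+\rho_i$, so both $f(u)$ and $f(v)$ are within $2\rho_i$ of~$\tau_i$.

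Now fix an edge of $T$ and one of its endpoints~$p$. The edge has a positive term in $R_i$ only if $|f(p)/\rho_i-\theta|<2$. This event has probability at most $4/K$. It also requires $K-2<f(p)/\rho_i<2K+2$, which holds for at most one index~$i$. Therefore $\mathbf{E}\bigl[\sum_iR_i\bigr]\le4\ell(T)/K$.

Finally, $\Phi$ is linear. Summing the bounds for all slices, taking expectations, and using~\eqref{eq:ci} and~\eqref{eq:len}, we get
\[
\ell(T)+\Phi(f)\le\Sigma+4\ell(T)/K\le(1+4/K)\,\Sigma .
\]
As $f$ was arbitrary, the lemma follows.
\end{proof}

\section{An approximation scheme for doubling spaces}\label{sec:ptas}

From now on the space has doubling dimension at most~$d$. We use the standard packing bound: for $R\ge r$, a ball of radius $R$ contains at most $(4R/r)^d$ points at pairwise distances greater than~$r$.

Let $G_i$ be the graph on $V_i$ that joins two representatives when their distance is at most $4H_i$. Put $\omega:=4H_i/r_i=16KM$ and $\kappa:=(4\omega)^d$. A ball of radius $4H_i$ contains at most $\kappa$ representatives. Both $\omega$ and $\kappa$ depend only on $\eps$ and~$d$.

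\subsection{Computing plans}

By Lemma~\ref{lem:dual}, the term $\pi_U(A)$ is the cost of an assignment that only involves nearby vertices. This allows the usual dynamic program on a tree decomposition. The details are in the appendix.

\begin{lemma}\label{lem:dp}
Given $U\subseteq V_i$ and a polynomial-size tree decomposition of $G_i[U]$ whose bags have at most $t$ vertices, a cheapest plan on $U$ can be computed in time $(\kappa t)^{O(t)}n^{O(1)}$.
\end{lemma}

To make $t$ small we will set some representatives aside. The next lemma bounds the resulting loss.

\begin{lemma}\label{lem:cut}
Let $X\subseteq V_i$ and $U:=V_i\setminus X$. Take a cheapest plan on $U$, and add the vertices of $X$ as roots. The resulting plan on $V_i$ costs at most $7\kappa^2H_i|X|$ more than a cheapest plan on~$V_i$.
\end{lemma}
\begin{proof}
Delete $X$ from a cheapest plan on $V_i$, and let $A$ be the set of remaining arcs. This creates at most $\kappa|X|$ new roots. By~\eqref{eq:drop}, the sum of the length and the term $\pi_{V_i}$ has not increased.

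Given a price function $f\le H_i$ on $U$, define a price function on $V_i$ by
\[
f'(v):=\min\Bigl\{H_i,\ \dist(v,X),\ \min_{u\in U}\bigl(f(u)+|uv|\bigr)\Bigr\}.
\]
It vanishes on $X$ and is at most $f$ on $U$. It differs from $f$ only at vertices within distance $H_i$ of $X$. There are at most $\kappa|X|$ such vertices, and each is the tail of at most $\kappa$ arcs. Hence $\pi_U(A)\le\pi_{V_i}(A)+\kappa^2H_i|X|$.

So the cheapest plan on $U$ costs at most $(3\kappa+\kappa^2)H_i|X|$ more than the cheapest plan on $V_i$. Adding $X$ as roots costs at most $3H_i|X|$, since $\pi_{V_i}(A')\le\pi_U(A')$ for any set $A'$ of arcs on~$U$.
\end{proof}

\subsection{A bound on the dense regions}

We cannot set aside a constant fraction of the representatives in every band, because the losses would add up over $\Theta(\log n)$ bands. However, large separators occur only where the point set is much denser than a curve, and such places are rare when all bands are counted together.

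For $j\ge1$, let $Y_{i,j}$ be the set of vertices $v\in V_i$ such that $\ball(v,2^jr_i)$ contains at least $48\cdot2^j$ vertices of~$V_i$.

\begin{lemma}\label{lem:dense}
We have $r_i|V_i|\le2\,\mst$ for each $i<L$. Moreover, $\sum_{i<L}r_i|Y_{i,j}|\le8(j+4)\,\mst$ for each $j\ge1$.
\end{lemma}
\begin{proof}
Embed $P$ isometrically in $\mathbb{R}^n$ with the maximum norm. Let $\Gamma$ be a minimum spanning tree, drawn with straight segments. If $|V_i|\ge2$, then the balls of radius $r_i/2$ around the vertices of $V_i$ are disjoint, and each contains a part of $\Gamma$ of length at least $r_i/2$. If $|V_i|=1$, we use $r_i<\mst$. This proves the first claim.

Let $\Hc(\sigma)$ be the infimum of the sum of the diameters, over all finite covers of $\Gamma$ by sets of diameter at most~$\sigma$. (This is the quantity used to define Hausdorff measure.) The function $\Hc$ is non-increasing, with values in $[0,\mst]$. Write $r:=r_i$ and $s:=2^jr$. We claim that
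\begin{equation}\label{eq:haus}
\Hc(r/2)-\Hc(8s)\ge r|Y_{i,j}|/8 .
\end{equation}

Assume that $Y_{i,j}\ne\emptyset$. Let $Q$ be a maximal subset of $Y_{i,j}$ with pairwise distances greater than $2s$. Let $Y^+$ be the set of vertices of $V_i$ within distance $2s$ of $Q$. Then $Y_{i,j}\subseteq Y^+$. Since the balls of radius $s$ around the points of $Q$ are disjoint, we also have $|Y^+|\ge48\cdot2^j|Q|$.

Take a cover of $\Gamma$ by sets of diameter at most $r/2$. For $v\in Y^+$, the distance to $v$ takes every value in $[0,r/4]$ on $\Gamma$, because $\Gamma$ is connected and contains another representative. So the sets that meet $\ball(v,r/4)$ have total diameter at least $r/4$. No set meets two of these balls, since representatives are more than $r$ apart.

Remove all these sets from the cover, and add the balls of radius $3s$ around the points of~$Q$. The result is a cover by sets of diameter at most $6s$. The sum of the diameters has decreased by at least $r|Y^+|/4-6s|Q|\ge r|Y^+|/8$. This proves~\eqref{eq:haus}.

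The left side of~\eqref{eq:haus} is a sum of $j+4$ consecutive differences of the form $\Hc(2^kr_0)-\Hc(2^{k+1}r_0)$. Each such difference occurs for at most $j+4$ values of~$i$. All of these differences together sum to at most $\mst$, which gives the second claim.
\end{proof}

\begin{lemma}\label{lem:thin}
Let $\delta:=1/(28\kappa^2K^2M)$. In polynomial time we can compute, for all $i<L$, a set $X_i\subseteq V_i$ and a tree decomposition of $G_i-X_i$ such that
\begin{enumerate}
\item $\sum_{i<L}r_i|X_i|\le\delta\cdot\mst$, and
\item each bag has at most $2^{O(d^2/\eps^2)}\log\log(n+2)$ vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\nu:=32^d$. Let $j_0$ be the smallest positive integer with
\[
16\nu\omega\,(8j_0+50)\,2^{-j_0}\le\delta ,
\]
and let $j_1:=j_0+\lceil\log_2L\rceil$. Then $j_0=O(d/\eps^2)$ and $2^{j_0}\ge16\omega$.

\emph{The clusters.} Fix $i$, and write $r:=r_i$ and $W:=4H_i=\omega r$. A \emph{cluster of rank $j$} is a subset of $V_i$ of diameter at most $s:=2^jr$. We start with the cluster $V_i$, whose rank is the smallest $j\ge j_0$ with $2^jr\ge\mst$. Clusters of rank $j_0$ are leaves.

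A cluster of rank $j>j_0$ is split by repeating the following step on the set $U$ of its remaining vertices, until $U$ is empty. Pick a center $x\in U$. There are at least $s/(16W)$ disjoint shells
\[
\{v\in U:\ a<|xv|\le a+W\}\qquad\text{with}\quad s/8\le a\le s/4-W .
\]
Choose one with the fewest vertices, and call it a \emph{separator}. Its size is at most
\begin{equation}\label{eq:sep}
16\,\omega\,2^{-j}\cdot|U\cap\ball(x,s/4)| .
\end{equation}
The set $U\cap\ball(x,a)$ becomes a child cluster of rank $j-1$. Remove the child and the separator from~$U$. No edge of $G_i$ joins the child to what is left of~$U$. The centers are more than $s/8$ apart, so a cluster is split in at most $\nu$ steps.

We put a separator into $X_i$ if $j>j_1$, or if it has more than $768\,\omega$ vertices. All other separators are \emph{kept}.

\emph{The size of $X_i$.} If a separator has more than $768\,\omega$ vertices, then $|U\cap\ball(x,s/4)|>48\cdot2^j$ by~\eqref{eq:sep}. In that case $U\cap\ball(x,s/4)\subseteq Y_{i,j}$. Clusters of equal rank are disjoint, so each vertex is counted in~\eqref{eq:sep} at most $\nu$ times per rank. Thus rank $j$ adds at most $16\nu\omega2^{-j}|Y_{i,j}|$ vertices to $X_i$ if $j\le j_1$, and at most $16\nu\omega2^{-j}|V_i|$ vertices otherwise. By Lemma~\ref{lem:dense},
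\[
\sum_{i<L}r_i|X_i|\le16\nu\omega\Bigl(\sum_{j>j_0}8(j+4)2^{-j}+2L\,2^{-j_1}\Bigr)\mst
\le16\nu\omega\,(8j_0+50)\,2^{-j_0}\,\mst\le\delta\cdot\mst .
\]

\emph{The tree decomposition.} Its nodes are the clusters. The bag of a cluster contains the kept separators made while splitting that cluster or one of its ancestors. The bag of a leaf also contains the leaf's own vertices. A vertex outside $X_i$ therefore occurs in all bags of one subtree, and in no other bag.

Consider an edge of $G_i-X_i$, and the lowest cluster that contains both of its ends. If this cluster is a leaf, then its bag contains the edge. Otherwise one end lies in a kept separator of this cluster, because different children are not adjacent. That end occurs in every bag of the subtree, and the other end occurs in at least one of them. So we have a tree decomposition. Each bag has at most $768\,\omega\nu\,(j_1-j_0)+2^{(j_0+2)d}$ vertices, which gives the stated bound.
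\end{proof}

\subsection{The algorithm}

Algorithm~\ref{alg} combines the steps above.

\begin{algorithm}[h]
\caption{\textsc{DegreeRestrictedTree}$(P,b,\eps)$}\label{alg}
\begin{algorithmic}[1]
\For{each offset $o\in\{0,\dots,K^2-1\}$}
\For{$i\gets0$ \textbf{to} $L-1$}
\State Compute an $r_i$-mini-ball covering $V_i$ of $P$ for the weights $b(p)-2$.
\State Compute $X_i$ and a tree decomposition of $G_i-X_i$. \Comment{Lemma~\ref{lem:thin}}
\State Compute a cheapest plan on $V_i\setminus X_i$, and add $X_i$ as roots. \Comment{Lemma~\ref{lem:dp}}
\EndFor
\State Merge the plans into a spanning tree $T$. \Comment{Lemma~\ref{lem:merge}}
\State Repair $T$ to obtain a feasible tree. \Comment{Lemma~\ref{lem:repair}}
\EndFor
\State \Return the shortest feasible tree found.
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Approximation scheme]\label{thm:main}
Let $P$ be a set of $n$ points in a metric space of doubling dimension at most $d$, with integer degree bounds $b(p)\ge3$, and let $0<\eps\le1$. There is a deterministic algorithm that computes a feasible spanning tree of length at most $(1+\eps)\,\opt$ in time $2^{2^{O(d^2/\eps^2)}}\cdot n^{O(1)}$.
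\end{theorem}
\begin{proof}
Every tree produced by the repair step is feasible. To bound the length, consider the offset given by Lemma~\ref{lem:offset}. By Lemmas~\ref{lem:split} and~\ref{lem:cut}, the plan computed on $V_i$ has cost
\[
c_i\le\ell(E_i)+5r_im_i+16Kr_{i+1}m_{i+1}+28\kappa^2KM\,r_i|X_i| .
\]
The sets $E_i$ are disjoint subsets of $T^*$. By Lemma~\ref{lem:thin}, the last terms sum to at most $\mst/K$. Also $9Knr_0\le9\,\mst/K$ and $\mst\le\opt$. Hence the quantity $\Sigma$ of Lemma~\ref{lem:merge} satisfies
\[
\Sigma\le\opt+(16K+9)\,\frac{2\,\opt}{K^2}+\frac{10\,\opt}{K}\le\Bigl(1+\frac{44}{K}\Bigr)\opt .
\]
By Lemmas~\ref{lem:merge} and~\ref{lem:repair}, the repaired tree has length at most $(1+4/K)(1+44/K)\,\opt$. Since $K\ge100/\eps$, this is at most $(1+\eps)\,\opt$.

It remains to bound the time of the dynamic programs, which dominate the dependence on $\eps$ and~$d$. The bags have at most $t=C\lambda$ vertices, where $\lambda:=\log\log(n+2)$ and $C=2^{O(d^2/\eps^2)}$. We may take $C\ge\kappa$. Then $t\log(\kappa t)=O(t^2)=O(C^4+\lambda^4)$. As $\lambda^4=O(\log n)$, we get $(\kappa t)^{O(t)}=2^{O(C^4)}n^{O(1)}$.
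\end{proof}

\begin{thebibliography}{99}
\bibitem{Arora} S.~Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. \emph{J. ACM} 45, 1998.
\bibitem{survey} S.~Arora. Approximation schemes for NP-hard geometric optimization problems: a survey. \emph{Math. Program.} 97, 2003.
\bibitem{AC} S.~Arora and K.~Chang. Approximation schemes for degree-restricted MST and red--blue separation problems. \emph{Algorithmica} 40, 2004.
\bibitem{Baker} B.~S. Baker. Approximation algorithms for NP-complete problems on planar graphs. \emph{J. ACM} 41, 1994.
\bibitem{BGK} Y.~Bartal, L.-A. Gottlieb, and R.~Krauthgamer. The traveling salesman problem: low-dimensionality implies a polynomial time approximation scheme. In \emph{Proc. STOC}, 2012.
\bibitem{BBM} M.~de Berg, L.~Biabani, and M.~Monemizadeh. $k$-Center clustering with outliers in the MPC and streaming model. arXiv:2302.12811, 2023.
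\bibitem{Chan} T.~M. Chan. Euclidean bounded-degree spanning tree ratios. \emph{Discrete Comput. Geom.} 32, 2004.
\bibitem{CRT} B.~Chazelle, R.~Rubinfeld, and L.~Trevisan. Approximating the minimum spanning tree weight in sublinear time. \emph{SIAM J. Comput.} 34, 2005.
\bibitem{PA} M.~Cygan, F.~V. Fomin, \L.~Kowalik, D.~Lokshtanov, D.~Marx, M.~Pilipczuk, M.~Pilipczuk, and S.~Saurabh. \emph{Parameterized Algorithms}. Springer, 2015.
\bibitem{FKKRY} S.~P. Fekete, S.~Khuller, M.~Klemmstein, B.~Raghavachari, and N.~Young. A network-flow technique for finding low-weight bounded-degree spanning trees. \emph{J. Algorithms} 24, 1997.
\bibitem{FH} A.~Francke and M.~Hoffmann. The Euclidean degree-4 minimum spanning tree problem is NP-hard. In \emph{Proc. SoCG}, 2009.
\bibitem{HM} D.~S. Hochbaum and W.~Maass. Approximation schemes for covering and packing problems in image processing and VLSI. \emph{J. ACM} 32, 1985.
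\bibitem{JR} R.~Jothi and B.~Raghavachari. Degree-bounded minimum spanning trees. \emph{Discrete Appl. Math.} 157, 2009.
\bibitem{KRY} S.~Khuller, B.~Raghavachari, and N.~Young. Low-degree spanning trees of small weight. \emph{SIAM J. Comput.} 25, 1996.
\bibitem{Mitchell} J.~S.~B. Mitchell. Guillotine subdivisions approximate polygonal subdivisions: a simple polynomial-time approximation scheme for geometric TSP, $k$-MST, and related problems. \emph{SIAM J. Comput.} 28, 1999.
\bibitem{MS} C.~Monma and S.~Suri. Transitions in geometric minimum spanning trees. \emph{Discrete Comput. Geom.} 8, 1992.
\bibitem{PV} C.~H. Papadimitriou and U.~V. Vazirani. On two geometric problems related to the travelling salesman problem. \emph{J. Algorithms} 5, 1984.
\bibitem{SL} M.~Singh and L.~C. Lau. Approximating minimum bounded degree spanning trees to within one of optimal. \emph{J. ACM} 62, 2015.
\bibitem{Talwar} K.~Talwar. Bypassing the embedding: algorithms for low dimensional metrics. In \emph{Proc. STOC}, 2004.
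\end{thebibliography}

\appendix
\section{Omitted proofs}

\subsection*{Proof of Lemma~\ref{lem:dual}}
This is a transportation problem, so its linear program has an integral optimum. The dual program maximizes $\sum_pa(p)\alpha(p)-\sum_qc(q)\beta(q)$ subject to $\beta\ge0$, $\alpha\le H$, and $\alpha(p)\le\beta(q)+|pq|$ for all $p,q$. Every price function $f\le H$ gives the dual solution $\alpha=\beta=f$.

Conversely, given a dual solution, let $f(p):=\min\{H,\ \min_q(\beta(q)+|pq|)\}$. This is a price function bounded by $H$, and $\alpha\le f\le\beta$. So its value is at least that of the given solution. \qed

\subsection*{Proof of Lemma~\ref{lem:repair}}
Apply Lemma~\ref{lem:dual} with $a(p):=\max(0,\deg_T(p)-b(p))$, $c(p):=\max(0,b(p)-\deg_T(p))$ and $H=\infty$. The capacities suffice, since $\sum_p\deg_T(p)<2n<\sum_pb(p)$. A minimum-cost flow computation gives an assignment of cost $\pi(T)$.

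Process its units one at a time. Suppose a unit is sent from $u$ to~$v$. At that moment $u$ has degree greater than $b(u)$, so it has a neighbor $x$ that is not on the path from $u$ to~$v$. Replace the edge $ux$ by $vx$. The result is a spanning tree, and it is longer by at most $|uv|$. The degree of $u$ decreases by one, that of $v$ increases by one, and no other degree changes. After the last unit, all bounds hold. \qed

\subsection*{Proof of Lemma~\ref{lem:dp}}
Apply Lemma~\ref{lem:dual} with $H=H_i$. The demand of a vertex is its out-degree in $A$, and its capacity is its weight plus its in-degree in~$A$. It follows that $\pi_U(A)$ is the minimum cost of the following assignment. Each arc $(x,y)$ either gets a \emph{host} $h\in U$, at cost $|xh|$, or gets no host, at cost~$H_i$. A vertex $h$ may host at most $w_i(h)$ arcs, plus one more if $h$ is the head of an arc. Hosts at distance more than $H_i$ from $x$ are never needed.

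A plan together with such an assignment is described by one \emph{label} for each vertex $y\in U$. The label states that $y$ is a root, or names its parent by a link, or names its parent by an arc together with the host of that arc, if any. A vertex has $O(\kappa^2)$ possible labels. Up to the constant $-3H_i$, the total cost is a sum of one term per label. There are two kinds of constraints.
\begin{itemize}
\item The capacity of each vertex $h$ must be respected. This involves only the labels of the vertices within distance $2H_i$ of~$h$. These vertices form a clique of $G_i[U]$, so some bag contains all of them.
\item The parent pointers must not form a cycle. Each pointer is an edge of $G_i[U]$, and each vertex has at most one pointer. So it is equivalent to require that the undirected multigraph of pointers is a forest.
\end{itemize}

We use the standard dynamic program for connectivity problems on a nice tree decomposition~\cite[Chapter~7]{PA}. A state consists of the labels of the vertices in the current bag, and the partition of the bag into the components formed by the pointers introduced so far. Each pointer is introduced once. A transition is rejected if it closes a cycle, or if it violates a capacity constraint whose vertices all lie in the bag. The cost of a label is added when its vertex is forgotten. There are $\kappa^{O(t)}t^{O(t)}$ states per node, which gives the stated running time. \qed

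\end{document}
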